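\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\R{{\mathbb R}}
\def\e{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Stability and plank inequalities]
{Stability and plank inequalities for bodies with holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove A.~Bezdek's conjecture on covering a circular annulus by planks.
If planks of widths $a_1,\dots,a_N$ cover the planar set $\{1/20\le |x|\le 1\}$, then
$$\sum a_i\ \ge\ 2+\frac1{200}\sum a_i\sin^2\theta_i,$$
where $\theta_i$ are the angles between their normals and a suitable direction.
We also answer the corresponding question for every planar convex body $K$ and every
interior point $p$. Unless $K$ is an equilateral triangle, planks covering $K$ outside a
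sufficiently small disc around $p$ have total width at least the minimal width of $K$.
In $\R^n$ the same holds for all smooth, all strictly convex and all centrally symmetric bodies.
The proofs treat the planks as a positive measure on the space of hyperplanes, and rest on a
stability estimate obtained by integrating against this measure.
\end{abstract}
\maketitle

\section{Introduction}

The plank problem goes back to Tarski's paper \cite{T} of 1932. A \emph{plank} of width $a>0$
in $\R^n$, $n\ge2$, is a closed region between two parallel hyperplanes at distance $a$.
The \emph{minimal width} $w(K)$ of a convex body $K$ is the width of the narrowest plank containing $K$.
Suppose that planks of widths $a_1,\dots,a_N$ cover $K$. Does it follow that
$$a_1+\dots+a_N\ge w(K)\,?$$
For the disc this was shown by Moese \cite{M} and Tarski. They used the fact that the measure with density
$\pi^{-1}(1-|x|^2)^{-1/2}$ on the unit disc has total mass $2$ and gives every plank at most its width.
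Bang \cite{Ba} proved that the answer is affirmative for all convex bodies; see \cite{V} for a survey.

A.~Bezdek \cite{Be} asked what happens if a small part of $K$ need not be covered. He conjectured that
the total width is still at least $2$ if a sufficiently small concentric disc is removed from the
unit disc; see also \cite[Section 3.4]{BMP}. The measure above gives only the bound
$2\sqrt{1-\e^2}$ for a hole of radius $\e$. Bezdek proved the corresponding statement for a square,
and raised the question for other bodies, the hole being a small homothetic copy of the body placed anywhere inside it.
White and Wisewell \cite{WW} characterized the polygons for which no such hole allows a saving; see also \cite{ZD}.
Ambrus, Huddell, Lai, Quirk and Williams \cite{AHLQW} extended the negative part of this result
to bodies with a spike in a direction of minimal width, placing the hole near the spike.
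As far as we know, the case of the disc has remained open.

In this paper we prove the conjecture, in the following stable form.

\begin{thm}\label{thm:disc}
Suppose that planks with widths $a_1,\dots,a_N$ and unit normals $u_1,\dots,u_N$ cover the annulus
$\{x\in\R^2:\ 1/20\le |x|\le 1\}$. Then there is a unit vector $e$ such that
\begin{equation}\label{eq:main}
\sum_{i=1}^N a_i\ \ge\ 2+\frac1{200}\sum_{i=1}^N a_i\left(1-\ip{u_i}{e}^2\right).
\end{equation}
In particular, the total width is at least $2$, and it equals $2$ only if the planks are parallel.
\end{thm}

The method is not restricted to the disc. Denote by $B(p,\e)$ the open ball with center $p$ and radius $\e$.
We call an interior point $p$ of $K$ \emph{removable} if there is $\e>0$ such that every finite
family of planks covering $K\setminus B(p,\e)$ has total width at least $w(K)$.
Countable families lead to the same notion, by compactness. In the plane we determine all removable points.

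\begin{thm}\label{thm:plane}
Let $K$ be a convex body in $\R^2$. If $K$ is not an equilateral triangle, then every interior point of $K$
is removable. If $K$ is an equilateral triangle, then no interior point is removable.
\end{thm}

No regularity is assumed here. Thus the theorem applies to Reuleaux triangles, and to
all the bodies of \cite{WW,AHLQW} other than the equilateral triangle: for these bodies,
arbitrarily small holes can help only if they approach the boundary.
In higher dimensions we have the following.

\begin{thm}\label{thm:space}
Let $K$ be a convex body in $\R^n$, $n\ge 2$, which is smooth (has a unique supporting hyperplane at every
boundary point), or strictly convex, or centrally symmetric. Then every interior point of $K$ is removable.
\end{thm}

Covering a compact set by finitely many of the holes given by these theorems, we get a uniform statement.

\begin{cor}
Let $K$ be a planar convex body other than an equilateral triangle, or a body as in Theorem \ref{thm:space},
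and let $A$ be a compact subset of its interior. There is $\e>0$ such that, for every $p\in A$,
planks covering $K\setminus B(p,\e)$ have total width at least $w(K)$.
\end{cor}

Our approach has a parallel in the stability results of Koldobsky and Ma \cite{KM} for the Busemann--Petty problem.
There a generalized intersection body is viewed as a positive functional on functions on a Grassmannian.
An inequality which holds for each section up to an error is integrated against this functional, and
the resulting error is controlled by the mass of the functional. In our setting,
a family of planks is a positive measure $\nu$ on the space of affine hyperplanes.
We compare a path through the hole with two paths that pass on either side of it. The error is estimated
for each hyperplane section of a cylinder around the hole, and then integrated against $\nu$.
It turns out to be a small multiple of the mass of $\sin^2\theta\,d\nu$, where $\theta$ measures
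the tilt of a hyperplane (Theorem \ref{thm:stab}). Bang's argument has a reserve proportional to the same
quantity, and this reserve absorbs the error.

Finding uncovered points by maximizing an auxiliary function is Bang's idea \cite{Ba},
and Lemma \ref{lem:bang} is a form of his lemma. We also do not claim as new the device of moving the center
in this lemma to produce many uncovered points; we recall it from recent work of Bakaev and Polyanskii on
partial coverings by planks.

The exception in Theorem \ref{thm:plane} is known (see \cite{ZD}) and easy to check.
The distances $d_1,d_2,d_3$ from an interior point $p$ of an equilateral triangle $K$ to its sides add up to $w(K)$.
The planks of widths $d_j-\delta$ laid along the sides leave uncovered only a triangle
of size $O(\delta)$ around $p$. Similarly, $1/20$ in Theorem \ref{thm:disc} cannot be replaced by a number
$r>2/3$. Indeed, if $u_1,u_2,u_3$ are unit vectors with zero sum, the planks $\{r/2\le\ip{x}{u_j}\le1\}$
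cover $\{r\le|x|\le1\}$ and have total width $3-3r/2$. We do not determine the optimal radius, and we do not
treat holes that approach the boundary of the body.

\section{Stability}

We write $B_2^n$ for the closed unit ball, $h_K$ for the support function of $K$, and
$H(u,m)=\{y:\ip{y}{u}=m\}$ for $|u|=1$, $m\in\R$. Let $u_1,\dots,u_N$ be unit vectors, and let
$f_1,\dots,f_N$ be non-negative step functions on $\R$ with compact support. They define a
\emph{plank measure} $\nu$ on the space of hyperplanes by
$$\int \varphi\,d\nu=\sum_{i=1}^N\int_\R \varphi(H(u_i,m))\,f_i(m)\,dm.$$
Its total mass is denoted by $\|\nu\|$. Under an integral sign, $u$ stands for the unit normal of the hyperplane $H=H(u,m)$.
The \emph{potential} of $\nu$ is the convex $C^1$ function
$$g_\nu(y)=\frac12\int \dist(y,H)\,d\nu(H).$$
Its gradient
\begin{equation}\label{eq:grad}
\nabla g_\nu(y)=\frac12\int \sgn(\ip{y}{u}-m)\,u\,d\nu
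\end{equation}
belongs to the origin-symmetric zonotope $Z=Z_\nu$ with support function
$$h_Z(v)=\frac12\int|\ip{u}{v}|\,d\nu.$$

Once a unit vector $e$ is chosen, we write $y=te+z=(t,z)$ with $z\in e^\bot$. We denote by
$\theta\in[0,\pi/2]$ the angle between the lines spanned by $u$ and $e$, and put
$$E(\nu)=\int\sin^2\theta\,d\nu.$$
For $1/2\le\kappa\le1$, we say that $y$ is \emph{$\kappa$-guarded} by $\nu$ if, for some $i$, we have
$f_i>\cos^2\theta_i+\kappa\sin^2\theta_i$ in a neighborhood of $\ip{y}{u_i}$.
For $\kappa=1$ we simply say \emph{guarded}; this notion does not depend on $e$.
The $i$-th term of $g_\nu$ has second derivative $f_i$ in the direction $u_i$, and the other terms are convex.
Hence at a $\kappa$-guarded point, for all small $h\ne0$,
\begin{equation}\label{eq:second}
g_\nu(y+hu_i)+g_\nu(y-hu_i)-2g_\nu(y)>(\cos^2\theta_i+\kappa\sin^2\theta_i)\,h^2.
\end{equation}

Given planks $\{|\ip{y}{u_i}-m_i|\le a_i/2\}$ and $\lambda>1$, let $f_i=\lambda$ on the interval of
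length $\lambda a_i$ centered at $m_i$, and $f_i=0$ elsewhere. We call the resulting measure the
\emph{$\lambda$-enlargement} of the planks. It gives mass $\lambda^2a_i$ to the $i$-th plank's hyperplanes, and it guards every
covered point.

For $x\in\R^n$ put
$$F_x(y)=g_\nu(y)-\tfrac12|y-x|^2.$$
Since $g_\nu$ is Lipschitz, $F_x$ attains its maximum. By (\ref{eq:second}), a point of local maximum
of $F_x$ is never guarded.

\begin{lem}\label{lem:bang}
Suppose that $\nu$ guards every point of $K\setminus B(p,\e)$.

{\rm(i)} If $x+Z\subset K$, then every point of maximum of $F_x$ lies in $(x+Z)\cap B(p,\e)$.

{\rm(ii)} If $x+Z+\rho B_2^n\subset K$, where $\rho>0$, then for all $y$
$$F_x(y)\le\max F_x+\rho\,(\e-|y-p|).$$

{\rm(iii)} If $x+Z\subset K$ and $-x+Z\subset K$, then $|x|\le\e$.
\end{lem}

\begin{proof}
A point of maximum satisfies $y=x+\nabla g_\nu(y)\in x+Z$ and is not guarded. This proves (i).

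For $|v|\le\rho$, the function $F_x(y)+\ip{v}{y-p}$ differs from $F_{x+v}(y)$ by a constant.
By (i) its maximum is attained in $B(p,\e)$, so it is at most $\max F_x+\rho\e$.
Maximizing over $v$ gives (ii).

Let $y_\pm$ be points of maximum of $F_{\pm x}$. By convexity of $g_\nu$,
$$F_x(y_+)\ge F_x(y_-+2x)\ge F_{-x}(y_-)+2\ip{x}{y_-+x},$$
and in the same way $F_{-x}(y_-)\ge F_x(y_+)-2\ip{x}{y_+-x}$. Adding these, we get
$2|x|^2\le\ip{x}{y_+-y_-}\le2\e|x|$.
\end{proof}

Now fix $e$ and $\kappa$. Let $g$ be the sum of $g_\nu$ and an affine function, and let $\tau\ge 0$ be such that
\begin{equation}\label{eq:tau}
|\nabla_z g|\le\kappa\tau\quad\text{on }\R^n,
\end{equation}
where $\nabla_z$ is the component of the gradient in $e^\bot$. For $s\in e^\bot$ define the continuous function
\begin{equation}\label{eq:phi}
\Phi_s(t)=\max_{z\in e^\bot}\Big(g(t,z)-\frac{t^2}2-\frac\kappa2|z-s|^2\Big).
\end{equation}
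By (\ref{eq:tau}), every point of maximum satisfies $|z-s|\le\tau$. These points form the paths
mentioned in the Introduction.

\begin{lem}\label{lem:convex}
Let $J$ be an open interval. If all points $(t,z)$ with $t\in J$ and $|z-s|\le\tau$ are $\kappa$-guarded,
then $\Phi_s$ is convex on the closure of $J$.
\end{lem}

\begin{proof}
Let $\Psi(t,z)$ be the expression maximized in (\ref{eq:phi}). Take $t\in J$ and a point of maximum $y=(t,z)$.
By (\ref{eq:second}), $\Psi(y+hu_i)+\Psi(y-hu_i)>2\Psi(y)$ for some $i$ and all small $h\neq0$. Therefore
$$\Phi_s(t+h\cos\theta_i)+\Phi_s(t-h\cos\theta_i)>2\Phi_s(t).$$
This forces $\cos\theta_i\ne0$, and shows that the difference of $\Phi_s$ and an affine function
has no local maximum in $J$. A continuous function with this property is convex.
\end{proof}

If the central path is guarded, $\Phi_0$ is convex, and its value at the midpoint of an interval is at most
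its mean value. The next result says that this inequality is stable when only the two side paths are guarded.

\begin{thm}\label{thm:stab}
Assume (\ref{eq:tau}). Let $J=[t_0-L,t_0+L]$, $s\in e^\bot$, $b=|s|+\tau$, and
$Q=\{(t,z):\ t\in J,\ |z|\le b\}$. Suppose that all points $(t,z)$ with $t\in J$ and
$\min\{|z-s|,|z+s|\}\le\tau$ are $\kappa$-guarded. Then
$$\Phi_0(t_0)\le\frac1{2L}\int_J\Phi_0(t)\,dt+
\frac{|s|\sqrt{L^2+b^2}}{2L}\int_{H\cap Q\ne\varnothing}\sin^2\theta\,d\nu.$$
\end{thm}

\begin{proof}
Put $\bar\Phi=(\Phi_s+\Phi_{-s})/2$. The formula
$$\Phi_s(t)=\max_{q\in e^\bot}\Big(g(t,s+q)-\frac\kappa2|q|^2\Big)-\frac{t^2}2$$
shows that $\Phi_s(t)$ is convex in $s$. Together with Lemma \ref{lem:convex}, this gives
\begin{equation}\label{eq:mean}
\Phi_0(t_0)\le\bar\Phi(t_0)\le\frac1{2L}\int_J\bar\Phi(t)\,dt.
\end{equation}
Fix $t\in J$, and let the maximum for $\Phi_{\pm s}(t)$ be attained at $y_\pm=(t,\pm s+q_\pm)$, where $|q_\pm|\le\tau$.
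Using $q_\pm$ as competitors for $\Phi_0(t)$, and then the convexity of $g$, we have
$$\Phi_{\pm s}(t)-\Phi_0(t)\le g(y_\pm)-g(t,q_\pm)\le\pm\ip{s}{\nabla g(y_\pm)}.$$
Both points $y_\pm$ lie in $Q_t=\{(t,z):|z|\le b\}$. By (\ref{eq:grad}), only hyperplanes meeting $Q_t$
contribute to $\nabla g(y_+)-\nabla g(y_-)$. Since $|\ip{s}{u}|\le|s|\sin\theta$,
\begin{equation}\label{eq:err}
\bar\Phi(t)-\Phi_0(t)\le\frac{|s|}2\int_{H\cap Q_t\ne\varnothing}\sin\theta\,d\nu.
\end{equation}
For a single hyperplane $H$, the set of $t\in J$ with $H\cap Q_t\neq\varnothing$ is the projection of the
section $H\cap Q$ to the axis. Its length is at most
$$\min\{2L,\,2b\tan\theta\}\le2\sqrt{L^2+b^2}\,\sin\theta.$$
We integrate this bound against the positive measure $\sin\theta\,d\nu$. By (\ref{eq:err}) and Fubini's theorem,
$$\int_J(\bar\Phi-\Phi_0)\,dt\le|s|\sqrt{L^2+b^2}\int_{H\cap Q\ne\varnothing}\sin^2\theta\,d\nu.$$
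Substituting this in (\ref{eq:mean}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Let $\e=1/20$, and let $e$ be a unit vector maximizing $\sum a_i|\ip{u_i}{e}|$. Suppose that (\ref{eq:main}) fails.
For $\lambda$ close to $1$, the $\lambda$-enlargement $\nu$ of the planks guards the annulus and satisfies
$\|\nu\|<2+E/200$, where $E=E(\nu)$. By the choice of $e$,
$$Z\subset RB_2^2,\qquad R=h_Z(e)=\frac12\int\cos\theta\,d\nu.$$
Put $\rho=1-R$. Since $1-\cos\theta\ge\frac12\sin^2\theta$,
\begin{equation}\label{eq:reserve}
\rho=1-\frac{\|\nu\|}2+\frac12\int(1-\cos\theta)\,d\nu>\frac{99}{400}E.
\end{equation}
In particular $0<\rho\le1$ and $\|\nu\|/2<1+\rho/99$.

We first show that $Z$ is thin. Let $\tau_0=\frac12\int\sin\theta\,d\nu$ and $\sigma=\sqrt{1-R^2}$, so that $\sigma^2\ge\rho$.
The triangle inequality for the unit vectors $(\cos\theta,\sin\theta)$ gives
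$R^2+\tau_0^2\le(\|\nu\|/2)^2\le1+0.021\rho$. Hence $\tau_0\le1.011\sigma$.
If $x\perp e$ and $|x|=0.41\sigma$, then for every $y\in Z$
$$|y\pm x|^2\le R^2+2|x|\tau_0+|x|^2\le R^2+\sigma^2=1.$$
By Lemma \ref{lem:bang}(iii), $0.41\sigma\le\e$, and so $\tau_0<1/8$.
Thus (\ref{eq:tau}) holds for $g=g_\nu$, $\kappa=1$ and $\tau=1/8$.

Let $M=\max F_0$. By Lemma \ref{lem:bang}(i), (ii), we have $\Phi_0(t_0)=M$ for some $|t_0|<\e$, and
$$\Phi_0(t)\le M+\rho(\e-|t|),\qquad t\in\R.$$
Apply Theorem \ref{thm:stab} with $L=0.9$ and $|s|=\e+\tau=0.175$, so that $b=0.3$.
The points in its hypothesis satisfy $|z|\ge\e$ and $t^2+|z|^2\le0.95^2+0.3^2<1$, so they are guarded.
The mean value of $|t|$ over $J$ is at least $L/2$. We obtain
$$0.4\rho=\Big(\frac L2-\e\Big)\rho\le\frac{0.175\sqrt{0.9}}{1.8}\,E\le0.093\,E.$$
By (\ref{eq:reserve}), the right-hand side is less than $0.38\rho$, a contradiction.
\end{proof}
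\medbreak

We now turn to arbitrary bodies. Here the reserve may fail to control the planks of one particular
direction, and we need a local version of the last argument which allows for this.
Put
$$g_\nu^0(y)=g_\nu(y)-g_\nu(0)-\ip{\nabla g_\nu(0)}{y}
=\int_{H\text{ separates }0\text{ and }y}\dist(y,H)\,d\nu.$$
This function is non-negative and increases with $\nu$, and $|\nabla_zg_\nu^0|\le\int\sin\theta\,d\nu$.
Given $e$ and $0<\gamma<1$, we call a hyperplane \emph{oblique} if $\sin\theta\ge\gamma$ and $\cos\theta\ge1/2$.
We denote by $\nu''$ the restriction of $\nu$ to the oblique hyperplanes, and put $\nu'=\nu-\nu''$.

\begin{lem}\label{lem:local}
For every $C\ge1$ and $0<\gamma<1$ there is $\delta>0$ such that no plank measure $\nu$, unit vector $e$ and number $\rho>0$
satisfy all of the following conditions.

{\rm(a)} Every $y$ with $\delta\le|y|\le1$ is guarded.

{\rm(b)} $g_\nu^0(y)\le\frac12|y|^2+\rho(\delta-|y|)$ for all $y\in\R^n$.

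{\rm(c)} $\|\nu\|\le C$ and $E(\nu)\le\delta$.

{\rm(d)} $E(\nu')\le C\rho$.
\end{lem}

\begin{proof}
Assume (a)--(d). We write $o(1)$ for quantities tending to zero as $\delta\to0$, uniformly for fixed $C$ and $\gamma$,
and we take $\delta$ small. Put
$$\beta=\frac1{480\,C^2},\qquad\eta=\frac{\gamma^2}{1280},\qquad\kappa=1-\beta.$$
The plan is to lower the weight of the oblique hyperplanes and to use the gain as an additional reserve.

An oblique hyperplane $H$ meets the axis at a point $(\xi,0)$, and $|t-\xi|\le2|z|$ for all $(t,z)\in H$.
The function $S(r)=\nu''\{|\xi|\le r\}$ is continuous and non-decreasing, $S(0)=0$, and
$S\le\delta/\gamma^2$. Let $T$ be a point of minimum of $S(r)-\eta r$ on $[0,1/2]$. Then $T=1/2-o(1)$ and
\begin{equation}\label{eq:select}
S(T-h)\ge S(T)-\eta h,\qquad0\le h\le T.
\end{equation}
In particular $S(T)\le\eta T$. Let $\omega$ be the restriction of $\nu''$ to $\{|\xi|\le T\}$, and define
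$$\mu=\nu'+(1-\beta\gamma^2)\,\omega,\qquad\tau'=\int\sin\theta\,d\nu',\qquad\tau=2\tau'+2S(T).$$
By the Cauchy--Schwarz inequality, $\tau'^2\le\min\{C^2\rho,\,C\delta\}$, so $\tau=o(1)$.
The function $g=g_\mu^0$ satisfies (\ref{eq:tau}); let $\Phi_s$ be the corresponding functions (\ref{eq:phi}).
For oblique hyperplanes $\cos^2\theta+\kappa\sin^2\theta\le1-\beta\gamma^2$. Hence, by (a),
every point $y=(t,z)$ with $|y|\ge\delta$ and $|t|+2|z|<T$ is $\kappa$-guarded by $\mu$.

Put $T'=T-2\tau$ and $A(t)=(\Phi_0(t)+\Phi_0(-t))/2$. By Lemma \ref{lem:convex}, $A$ is convex on $[\delta,T']$.
Apply Theorem \ref{thm:stab} to $\mu$, with $t_0=0$, $L=1/4$ and $|s|=\delta+\tau=o(1)$.
The oblique hyperplanes meeting $Q$ have $|\xi|\le1/3$. Since $\Phi_0(0)\ge g(0)=0$, we get from (d)
\begin{equation}\label{eq:lower}
0\le4\int_0^{1/4}A(t)\,dt+o(1)\,\big(C\rho+S(1/3)\big).
\end{equation}

Next we estimate $A$ from above. We have $g_\mu^0\le g_\nu^0-\beta\gamma^2g_\omega^0$.
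If $y=(t,z)$ is a point of maximum for $\Phi_0(t)$, then $|z|\le\tau$, and (b) gives
\begin{equation}\label{eq:upper}
\Phi_0(t)\le D-\rho|t|-\beta\gamma^2g_\omega^0(y),\qquad D=\rho\delta+\frac\beta2\tau^2.
\end{equation}
In particular $A\le D$ everywhere. Let $y_\pm$ be points of maximum for $t=\pm T'$.
An oblique hyperplane with $0<\pm\xi<T-4\tau$ separates $0$ from $y_\pm$, and its distance from $y_\pm$ is at least
$\frac12(T-4\tau-|\xi|)$. Therefore
$$g_\omega^0(y_+)+g_\omega^0(y_-)\ge\frac I2,\qquad I=\int_0^{T-4\tau}S(r)\,dr.$$
As $T'\ge1/3$, inequality (\ref{eq:upper}) yields
$$A(T')\le D-G,\qquad G=\frac\rho3+\frac{\beta\gamma^2I}4>0.$$
By convexity, $A(t)\le D-2G(t-\delta)$ on $[\delta,T']$. Hence $4\int_0^{1/4}A\le D-G/5$.
Also $I\ge S(1/3)/10$, so both $\rho\delta$ and the last term of (\ref{eq:lower}) are $o(1)G$. Thus
\begin{equation}\label{eq:G}
\frac G5\le\frac\beta2\tau^2+o(1)\,G.
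\end{equation}

It remains to bound $\tau$. By (\ref{eq:select}) and $S(T)\le\eta T$,
$$I=\int_{4\tau}^TS(T-h)\,dh\ge\frac{(S(T)-4\eta\tau)_+^2}{2\eta}.$$
So $\tau=2\tau'+2S(T)\le2\tau'+8\eta\tau+2\sqrt{2\eta I}$. Since $\eta\le1/16$, this implies
$\tau^2\le32\tau'^2+64\eta I$, and
$$\frac\beta2\tau^2\le16\beta C^2\rho+32\beta\eta I=\frac G{10}.$$
This contradicts (\ref{eq:G}).
\end{proof}

The following lemma computes the reserve in Bang's argument for an arbitrary body.

\begin{lem}\label{lem:dual}
Let $K$ be a convex body in $\R^n$ with minimal width $w$ and inradius $r_K$, and let $\nu$ be a plank measure with $\|\nu\|<w$.
There exist $x\in\R^n$, $\rho>0$, unit vectors $v_0,\dots,v_n$ and numbers $\alpha_j\ge0$ such that
$\sum\alpha_j=1$, $\sum\alpha_jv_j=0$, $x+Z+\rho B_2^n\subset K$, and
\begin{equation}\label{eq:contact}
h_K(v_j)=\ip{x}{v_j}+h_Z(v_j)+\rho,\qquad j=0,\dots,n.
\end{equation}
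Moreover, put
\begin{equation}\label{eq:N}
r=\sum\alpha_jh_K(v_j),\qquad \mathcal N(u)=\frac w{2r}\sum\alpha_j|\ip{u}{v_j}|.
\end{equation}
Then $r\ge r_K$, $\mathcal N\le1$ on the unit sphere, and
\begin{equation}\label{eq:rho}
\rho=\frac rw\Big(w-\|\nu\|+\int\big(1-\mathcal N(u)\big)\,d\nu\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $\rho$ be the maximum over $x$ of $\min_{|v|=1}\big(h_K(v)-h_Z(v)-\ip{x}{v}\big)$, attained at $x$.
The origin lies in the convex hull of the vectors $v$ at which the minimum is attained; otherwise a small
shift of $x$ would increase the minimum. Carath\'eodory's theorem gives $v_j$ and $\alpha_j$ satisfying (\ref{eq:contact}).
Summing (\ref{eq:contact}) with the weights $\alpha_j$ gives (\ref{eq:rho}). Comparison with an inscribed ball shows that $r\ge r_K$.

Since $K-K\supset wB_2^n$, for every unit vector $u$ the body $K$ contains a segment of length $w$ parallel to $u$.
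If $c$ is its midpoint, then
\begin{equation}\label{eq:chord}
h_K(v_j)\ge\ip{c}{v_j}+\frac w2|\ip{u}{v_j}|.
\end{equation}
Summing with the weights $\alpha_j$, we get $\mathcal N(u)\le1$. Now $\rho>0$ by (\ref{eq:rho}), and the
inclusion follows from the definition of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:plane} and \ref{thm:space}]
The equilateral triangle was treated in the Introduction. Let $K$ be any other body covered by the theorems,
scaled so that $w(K)=1$, and suppose that an interior point $p$ is not removable.
Then there are $\e_k\to0$ and plank measures $\nu_k$ with $\|\nu_k\|<1$ which guard $K\setminus B(p,\e_k)$.
Discarding planks that miss $K$, we may assume that all the hyperplanes involved meet a fixed ball.
Let $x_k,\rho_k,v_{j,k},\alpha_{j,k},r_k,\mathcal N_k$ be given by Lemma \ref{lem:dual}.

Let $y_k$ be a point of maximum of $g_{\nu_k}(y)-\frac12|y-x_k|^2$. By Lemma \ref{lem:bang},
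$y_k\in(x_k+Z_{\nu_k})\cap B(p,\e_k)$. In coordinates with origin at $y_k$, part (ii) of that lemma gives
\begin{equation}\label{eq:kink}
0\le g_{\nu_k}^0(y)\le\tfrac12|y|^2+\rho_k(2\e_k-|y|).
\end{equation}
Taking $|y|=\rho_k$, we see that $\rho_k\le4\e_k\to0$.

We will find $d>0$, $0<\gamma<1$, a constant $C$ and unit vectors $e_k$ such that $B(p,2d)\subset K$ and, along a subsequence,
\begin{equation}\label{eq:goal}
\int_{H\cap B(p,2d)\ne\varnothing}\sin^2\theta\,d\nu_k\to0,\qquad E(\nu_k')\le C\rho_k,
\end{equation}
where angles are measured from $e_k$. This will finish the proof. Indeed, restrict $\nu_k$ to the hyperplanes
meeting $B(p,2d)$, move the origin to $y_k$ and dilate by $1/d$. The restriction preserves (\ref{eq:kink}) and does not
affect which points of $B(p,2d)$ are guarded. So, with a fixed constant in place of $C$, conditions (a)--(d) of Lemma \ref{lem:local}
hold for any prescribed $\delta$ when $k$ is large, which is impossible.

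Pass to a subsequence along which $x_k\to x$, $v_{j,k}\to v_j$, $\alpha_{j,k}\to\alpha_j$, and $\nu_k\to\nu$ weakly.
Define $r$ and $\mathcal N$ by (\ref{eq:N}), and $g_\nu$, $Z$ as before. Then $\mathcal N_k\to \mathcal N$ uniformly on the sphere,
and $g_{\nu_k}\to g_\nu$ locally uniformly. Also $p\in x+Z$, the point $p$ is a point of maximum of
$F_x=g_\nu-\frac12|\cdot-x|^2$, and (\ref{eq:contact}) holds with $\rho=0$.
Call a unit vector $u$ \emph{tight} if $\mathcal N(u)=1$. By (\ref{eq:rho}), $\|\nu\|=1$, and $\nu$ is concentrated on
hyperplanes with tight normals.

\smallbreak
\emph{Case 1: there is only one pair $\pm e$ of tight vectors.}
Then $Z=[-e/2,e/2]$. If $\ip{e}{v_j}=0$ for some $j$, then (\ref{eq:contact}) gives $h_K(v_j)=\ip{p}{v_j}$, which is
impossible for an interior point. So there is a neighborhood $U$ of $e$ on the sphere on which, for large $k$, each $\ip{u}{v_{j,k}}$ has the
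sign of $\ip{e}{v_j}$. On $U$ we have $\mathcal N_k(u)=\ip{q_k}{u}$, where
$$q_k=\frac1{2r_k}\sum\alpha_{j,k}\,\sgn\ip{e}{v_j}\,v_{j,k}.$$
Since $\ip{q_k}{u}\le \mathcal N_k(u)\le1$ for all unit vectors $u$, we have $|q_k|\le1$; also $\ip{q_k}{e}\to1$.
Put $e_k=q_k/|q_k|$. Then $1-\mathcal N_k\ge1-\cos\theta\ge\frac12\sin^2\theta$ on $U\cup(-U)$, while outside this set $1-\mathcal N_k$ is
bounded below by a positive constant for large $k$. By (\ref{eq:rho}), $E(\nu_k)\le C\rho_k$, and (\ref{eq:goal}) holds with any $\gamma$ and any small $d$.

Case 1 always occurs under the assumptions of Theorem \ref{thm:space}. To see this, let $u$ be tight, and take a segment in $K$
of length $1$ parallel to $u$. Equality holds in (\ref{eq:chord}) whenever $\alpha_j>0$, so each of the
corresponding supporting hyperplanes contains an endpoint of the segment.
If $K$ is smooth, there are at most two distinct vectors $v_j$ with $\alpha_j>0$. They are opposite, so $\mathcal N$ is
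a multiple of the absolute value of a linear function.
If $K$ is strictly convex, each of these hyperplanes touches $K$ at a single point. These points do not all coincide, since $r>0$,
so they determine the segment.
If $K$ is centrally symmetric, then $r\ge r_K=1/2$, and $\mathcal N(u)=1$ forces $u=\pm v_j$ whenever $\alpha_j>0$.
This proves Theorem \ref{thm:space}.

\smallbreak
\emph{Case 2: $n=2$, and there are at least two pairs of tight vectors.}
The vectors $v_j$ with $\alpha_j>0$ cannot all be parallel. Hence $\alpha_0,\alpha_1,\alpha_2>0$, and the
supporting lines of $K$ with normals $v_j$ bound a triangle $\Delta\supset K$.
Let $d_j(y)=h_K(v_j)-\ip{y}{v_j}$. Then $\sum\alpha_jd_j\equiv r$, so the altitudes of $\Delta$ have lengths $r/\alpha_j$.
The three numbers $\alpha_j\ip{u}{v_j}$ have zero sum, so
\begin{equation}\label{eq:max}
\mathcal N(u)=\max_j\frac{\alpha_j}r|\ip{u}{v_j}|,
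\end{equation}
and the same formula holds for $\mathcal N_k$. Thus the tight vectors are those $\pm v_j$ for which the altitude has length $1$.
For such $j$, the body $K$ contains a unit segment parallel to $v_j$, and this segment must have an endpoint at the vertex of $\Delta$ opposite to the
$j$-th side. If all three $v_j$ were tight, $K=\Delta$ would be an equilateral triangle. So we may assume that
$r=\alpha_1=\alpha_2>\alpha_0$. The relation $\sum\alpha_jv_j=0$ then gives
\begin{equation}\label{eq:angle}
-1<\ip{v_1}{v_2}<-1/2,
\end{equation}
and $K$ contains the side of $\Delta$ with normal $v_0$, which we call the base.

Use the coordinates $\xi=d_1(y)$ and $\zeta=1-d_2(y)$. The base is $\{0\le\xi=\zeta\le1\}$, and the interior of $\Delta$ is $\{0<\xi<\zeta<1\}$.
The measure $\nu$ is the sum of a measure $\nu^1$ on the lines $\xi={\rm const}$ and a measure $\nu^2$ on the lines $\zeta={\rm const}$.
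Let $\varphi(\xi)$ and $\psi(\zeta)$ be the densities of their absolutely continuous parts. At almost every point, $g_\nu$ has a
second order Taylor expansion with Hessian $\varphi(\xi)\,v_1\otimes v_1+\psi(\zeta)\,v_2\otimes v_2$.
Denote the largest eigenvalue of this matrix by $\Lambda(\varphi(\xi),\psi(\zeta))$. We claim that
\begin{equation}\label{eq:eig}
\Lambda(\varphi(\xi),\psi(\zeta))\ge1\quad\text{almost everywhere in }K.
\end{equation}
Otherwise, for a suitable $x'$, the function $g_\nu-\frac12|\cdot-x'|^2$ would have a strict local maximum at an interior
point $y'\ne p$ of $K$. For large $k$, the function $g_{\nu_k}-\frac12|\cdot-x'|^2$ would then have a local maximum near $y'$,
at a point guarded by $\nu_k$, and this is impossible.

Every compact part of the open base has a one-sided neighborhood in $K$. So we can put $\zeta=\xi+h$ in (\ref{eq:eig}) and let
$h\downarrow0$ along a suitable sequence. Since translations are continuous in $L_1$, we get
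$$1\le\Lambda(\varphi(\xi),\psi(\xi))\le\varphi(\xi)+\psi(\xi)\quad\text{for almost all }\xi\in(0,1).$$
As $\|\nu\|=1$, both inequalities are equalities, and $\nu^1,\nu^2$ are absolutely continuous and concentrated on $(0,1)$.
The largest eigenvalue equals the trace only if $\varphi\psi=0$. Hence $\varphi$ takes only the values $0$ and $1$, and $\psi=1-\varphi$.
Now (\ref{eq:eig}) gives $\varphi(\xi)\ge\varphi(\xi+h)$ for almost all $(\xi,h)$, with $\xi$ in any given compact part of $(0,1)$ and $h>0$ small.
So $\varphi$ is non-increasing. Thus, for some $c\in[0,1]$, the measures $\nu^1$ and $\nu^2$ are the
Lebesgue measures on $[0,c]$ and $[c,1]$, respectively.

Suppose that $\xi(p)\le c\le\zeta(p)$. At least one of these inequalities is strict. Both $\xi$ and $\zeta$ increase in the direction $v_2-v_1$,
so a short segment starting at $p$ and parallel to $v_2-v_1$ lies, apart from $p$, in $\{0<\xi<c<\zeta<1\}$.
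The second derivative of $g_\nu$ along this segment, with respect to length, equals $1-\ip{v_1}{v_2}>1$.
Since $\nabla F_x(p)=0$, the function $F_x$ increases along the segment, contrary to the maximality of $F_x(p)$.

Therefore $\zeta(p)<c$ or $\xi(p)>c$. Interchanging $v_1$ and $v_2$ if necessary, we find $d>0$ such that $B(p,2d)\subset K$ and
$\nu$-almost every line meeting the closure of this disc has normal $\pm v_1$. Put $e_k=v_{1,k}$. The first part of (\ref{eq:goal}) follows
from weak convergence. Let $\gamma$ be half the sine of the angle between $v_1$ and $v_2$. By (\ref{eq:angle}), for large $k$ all lines with
normals in a fixed neighborhood of $\pm v_2$ are oblique. Consider formula (\ref{eq:max}) for $\mathcal N_k$ at the normal of a line which is not oblique.
The coefficients $\alpha_{j,k}/r_k$ are at most $1$. So the term with $j=1$ is at most $\cos\theta$, the term with $j=2$ is bounded away from $1$,
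and the same is true for $j=0$ because $\alpha_0<r$. Hence $1-\mathcal N_k\ge c'\sin^2\theta$ for such lines, with $c'>0$ independent of $k$.
By (\ref{eq:rho}), $E(\nu_k')\le C\rho_k$. This proves (\ref{eq:goal}), and with it Theorem \ref{thm:plane}.
\end{proof}

\end{document}
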